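# Equidistribution of dense subgroups of simple Lie groups: a spectral gap criterion and a counterexample

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a symmetric, compactly supported random walk on a non-compact simple Lie group has an essential spectral gap if and only if it does not concentrate near proper subgroups. For walks with algebraic entries, only exact algebraic subgroups need to be tested. The gap implies Bougerol's local limit theorem on the group itself and, for free groups, equidistribution of word balls. We also show that some hypothesis is necessary. There is a finitely supported symmetric walk generating a dense subgroup of $\mathrm{SL}_2(\mathbb R)$ all of whose local limits are singular. This disproves the conjectured general local limit theorem.

## 1. Introduction

### The problem and previous work

Let $S\ni e$ be a finite symmetric set generating a dense subgroup of a Lie group $G$. Breuillard [Br] asked whether the ratios $|S^n\cap U|/|S^n\cap V|$ converge and to what measure, and considered the same question for random walks. He treated simply connected nilpotent groups and noted that the semisimple case, even $\mathrm{SL}_2(\mathbb R)$, was open. General local limit theorems are now known for nilpotent groups [BB] and for random isometries of Euclidean space [V].

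Throughout, $G$ is a connected non-compact Lie group with finite centre and simple Lie algebra $\mathfrak g$, of dimension $d$. Let $G=KAN$ be an Iwasawa decomposition and $P\supset AN$ the minimal parabolic subgroup. Let $\lambda$ be the left regular representation and $\pi$ the quasi-regular representation on $L^2(G/P)$. Put
$$\ell=\dim A+2\,\#\{\text{positive indivisible roots}\},$$
so that $\ell=3$ for $\mathrm{SL}_2(\mathbb R)$.

Let $\mu$ be a symmetric, compactly supported probability measure whose support generates a dense subgroup $\Gamma$. Write $\mu^n$ for its convolution powers, $T=\lambda(\mu)$, and $\sigma=\|T\|<1$. The expected local limit theorem is the vague convergence
$$n^{\ell/2}\sigma^{-n}\mu^n\longrightarrow c\,\psi(g)\,dg,\tag{LLT}$$
where $c>0$ and $\psi$ is continuous and positive.

Bougerol [Bo] proved (LLT) under an absolute continuity assumption. It has been conjectured for every measure with finite second moment whose support generates a dense semigroup; see [K, after Theorem 1.1].

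For finitely supported measures the best previous result is Kogler's [K]. He proved (LLT) for right-$K$-invariant test functions, assuming that $\pi(\mu)$ is quasi-compact. Quasi-compactness was known for specially constructed measures, and for measures sufficiently close to the identity in terms of their Diophantine constants [Bou, BISG, BQ, K]. I know of no earlier equidistribution theorem for word balls in these groups.

### Results

Fix a left-invariant Riemannian metric, with open balls $B_r$ about $e$. An *algebraic subgroup* of $G$ is the preimage under $\mathrm{Ad}$ of an algebraic subgroup of $\mathrm{GL}(\mathfrak g)$. Call $\mu$ *algebraic* if it has finite support and the matrices in $\mathrm{Ad}(\Gamma)$ have algebraic entries in some basis.

**Theorem A.** *The following conditions are equivalent.*

- **(NC)** *There are $c_*,C_*>0$ such that, for all large $n$ and all proper closed connected subgroups $H$,*
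$$\mu^{2n}(B_1\cap HB_{e^{-C_*n}})\le e^{-c_*n}\sigma^{2n}.$$
- **(SG)** *There is $b\in C_c(G)$ with $\|T-\lambda(b)\|<\sigma$.*

*If $\mu$ is algebraic, they are also equivalent to:*

- **(ES)** *There is $c_*>0$ such that $\mu^{2n}(B_1\cap H)\le e^{-c_*n}\sigma^{2n}$ for all large $n$ and all proper algebraic subgroups $H$.*

*Suppose these conditions hold. Then $\pi(\mu)$ has a unique positive unit eigenfunction $\varphi$ with eigenvalue $\sigma$, and (LLT) holds on $G$ with $\psi(g)=\langle\pi(g)\varphi,\varphi\rangle$.*

*Suppose moreover that $g_1,\dots,g_k$ freely generate $\Gamma$, that $\mu$ is uniform on the $g_i^{\pm1}$, and that $S=\{e,g_1^{\pm1},\dots,g_k^{\pm1}\}$. Let $\omega$ be the larger root of $\omega+(2k-1)/\omega=2k\sigma$. Then there is $c'>0$ such that*
$$n^{\ell/2}\omega^{-n}\,|S^n\cap U|\longrightarrow c'\int_U\psi\,dg\tag{1.1}$$
*for every bounded Borel set $U$ with Haar-null boundary.*

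The equivalence of (NC) and (SG) is a non-compact counterpart of the theorem of Bourgain–Gamburd [BG] and Benoist–de Saxcé [BdS]. It requires no closeness to the identity. Unlike in the nilpotent case, the limit measure is never Haar measure, since $\int\psi\,d\mu=\sigma<1=\psi(e)$.

Let $\sigma_\Gamma$ be the norm of convolution by $\mu$ on $\ell^2(\Gamma)$. One always has $\sigma\ge\sigma_\Gamma$.

**Corollary B.** *Let $\mu$ be algebraic.*

1. *For $G=\mathrm{SL}_2(\mathbb R)$, (SG) holds if and only if $\sigma>\sigma_\Gamma$. For simple random walk on a free group of rank $k$, this is equivalent to $\limsup|S^n\cap U|^{1/n}>\sqrt{2k-1}$ for some bounded $U$.*
2. *Suppose $g_1,\dots,g_k\in\mathrm{SL}_2(\mathbb R)$ have algebraic entries, generate a free group of rank $k\geq2$, and have operator norms less than $\sqrt{2k-1}$. Then this group is dense, its simple random walk satisfies (LLT), and (1.1) holds.*
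3. *For every $G$ and $p>0$ there is a neighbourhood $V$ of $K$, depending only on $G$ and $p$, such that (SG) and (LLT) hold whenever $\mu$ is supported in $V$ and all its atoms have mass at least $p$.*

For example, part 2 applies to $\begin{pmatrix}1&t\\0&1\end{pmatrix}$ and its transpose with $t=\sqrt2-1$. They generate a free group because a Galois conjugate of $t$ has modulus greater than $2$.

To state the counterexample, work in $\mathrm{PSL}_2(\mathbb R)$ and put
$$u(y)=\begin{pmatrix}1&y\\0&1\end{pmatrix},\qquad D=\begin{pmatrix}2&0\\0&1/2\end{pmatrix},\qquad N=u(\mathbb R).$$
Let $\nu$ be the law of $u(\xi)D^Xu(\xi')$. Here $\xi,\xi'$ are uniform signs, $X$ takes the values $-1,0,1$ with probabilities $\frac14,\frac12,\frac14$, and the three variables are independent.

**Theorem C.** *For almost every point of the hyperbolic plane, the half-turn $a$ about that point has the following property. For all small $\varepsilon>0$, the finitely supported symmetric measure*
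$$\mu=(\nu+\varepsilon\delta_a)/(1+\varepsilon)$$
*generates a dense subgroup $\Gamma$. For every non-empty bounded open set $U$ one has $\mu^n(U)\asymp\sigma^nn^{-3/2}$ for large $n$. Every vague limit point of $n^{3/2}\sigma^{-n}\mu^n$ is carried by $\Gamma N\Gamma$, a countable union of curves.*

Thus no normalisation of $\mu^n$ converges to a non-zero absolutely continuous measure, even along a subsequence. Splitting each atom equally between its two lifts gives the same example in $\mathrm{SL}_2(\mathbb R)$.

The word-ball question remains open for non-free groups, and for free groups outside Theorem A. I do not know whether a counterexample with algebraic entries exists.

### Method and external inputs

The Bourgain–Gamburd method needs measures with controlled support, whereas $\mu^n$ escapes at linear speed. Lemma 2.1 removes this obstacle: the escaping part has exponentially small *operator norm* relative to $\sigma^n$.

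Theorem C is inspired by Cartwright's observation [C] that a walk on a free product can inherit the local behaviour of one factor. The main work is to control approximate returns in $G$, in addition to exact returns in $\Gamma$.

Besides classical facts, we use three results. Let $Z$ be the centre of $G$, write $|\cdot|$ for Haar measure of subsets of $G$, and put $\chi_\delta=1_{B_\delta}/|B_\delta|$.

**Flattening** ([BISG, Lemma 4.1], following [BdS]). *Given $\alpha,\kappa>0$ there is $\gamma>0$ with the following property. Let $\Omega$ be compact, $\delta$ sufficiently small, and $\eta$ a symmetric probability measure on $\Omega$. Suppose $\|\eta*\chi_\delta\|_2\ge\delta^{-\alpha}$, and $\eta^2(ZHB_\rho)\le\delta^{-\gamma}\rho^\kappa$ for all $\rho\ge\delta$ and all proper closed connected $H$. Then $\|\eta^2*\chi_\delta\|_2\le\delta^\gamma\|\eta*\chi_\delta\|_2$.*

The lemma is stated there for trivial centre and a matrix metric. Passing to $G/Z$ and changing the metric on a compact set alter these quantities by bounded factors, which are absorbed by decreasing $\alpha$ and $\gamma$.

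**Kogler's theorem** ([K, Theorem 1.1]). *If the essential spectral radius of $\pi(\mu)$ is less than $\sigma$, then $n^{\ell/2}\sigma^{-n}\mu^n(f)$ has a finite positive limit for every non-zero, non-negative, right-$K$-invariant $f\in C_c^\infty(G)$.* We use this only to identify the normalising sequence.

**Uniform escape** (Becker–Breuillard [BeB, Corollary 1.2]). *There is $\epsilon_d>0$ with the following property. Let $\Gamma$ be a countable subgroup of a connected semisimple algebraic group $\mathbb G\le\mathrm{GL}_d$. Let $\mu$ be a probability measure on $\Gamma$ giving mass at most $1-p$ to every coset of a proper algebraic subgroup. Then $\mu$ has norm at most $1-p\epsilon_d$ on $\ell^2(\Gamma/H)$ for every non-Zariski-dense $H\le\Gamma$.* We use this only in Corollary B(3).

Constants $c,C$ may change from line to line.

## 2. Three estimates

Give $\mathfrak g$ the Cartan inner product. Then $\mathrm{Ad}(K)$ is orthogonal and $\|\mathrm{Ad}\,g\|=\|\mathrm{Ad}\,g^{-1}\|$.

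**Lemma 2.1.** *Let $0<\varepsilon<1$, and let $\mu^n_{\rm far}$ be the restriction of $\mu^n$ to $\{\|\mathrm{Ad}\,g\|>e^{\varepsilon n}\}$. There is $c(\varepsilon)>0$ such that, for large $n$,*
$$\|\lambda(\mu^n_{\rm far})\|\le e^{-c(\varepsilon)n}\sigma^n.$$

*Proof.* We apply Davies' method of exponential weights to the Iwasawa coordinate. Write $x\in k(x)\exp(h(x))N$, with $k(x)\in K$ and $h(x)\in\mathrm{Lie}(A)$. Given $x_0\in G$ and $g_1,\dots,g_n\in\operatorname{supp}\mu$, put
$$x_i=g_ix_{i-1},\qquad p_i=k(x_i)^{-1}g_ik(x_{i-1}).$$
The element $p_i$ lies in a fixed compact subset of $AN$, and its $A$-component is $\exp(h(x_i)-h(x_{i-1}))$. In particular these increments of $h$ are bounded.

In a suitable basis $\mathrm{Ad}(AN)$ is upper triangular. An entry of $\mathrm{Ad}(p_n\cdots p_1)$ is a sum of $O(n^d)$ terms. Each term has fewer than $d$ off-diagonal factors, and the runs of diagonal factors between them telescope. Hence
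$$\|\mathrm{Ad}(g_n\cdots g_1)\|\le Cn^d\exp\Big(C\max_i|h(x_i)-h(x_0)|\Big).$$
If the left side exceeds $e^{\varepsilon n}$ and $n$ is large, then $f(x_i)-f(x_0)\ge c\varepsilon n$ for some $i$ and some $f$ among the coordinates of $\pm h$.

For such an $f$ and $s>0$, set
$$T_{f,s}F(x)=\int e^{s(f(gx)-f(x))}F(gx)\,d\mu(g).$$
Symmetry of $\mu$ gives
$$|\langle T_{f,s}F,F\rangle|\le\iint\cosh\big(s(f(gx)-f(x))\big)\,|F(gx)F(x)|\,dx\,d\mu(g)\le e^{Cs^2}\sigma\|F\|_2^2.$$
Berger's power inequality for the numerical radius [P] yields $\|T_{f,s}^i\|\le2e^{Cs^2i}\sigma^i$. For $F\ge0$, the preceding paragraph gives the pointwise bound
$$\lambda(\mu^n_{\rm far})F\le e^{-sc\varepsilon n}\sum_f\sum_{i\le n}T_{f,s}^iT^{n-i}F.$$
The norm is therefore at most $Cn\,\sigma^ne^{(Cs^2-sc\varepsilon)n}$. Take $s$ to be a small multiple of $\varepsilon$. ∎

Next let $H$ be a closed subgroup, $\Omega$ a compact set, $g\in G$ and $0<\rho\le1$. Put
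$$Q=\Omega\cap gHB_\rho,\qquad W=(H\cap B_{1/4})B_\rho.$$
Then
$$\mu^m(Q)\,|W|\le\langle T^m1_W,1_{QW}\rangle,\qquad |QW|\le C_\Omega|W|.\tag{2.1}$$
The first inequality is immediate. For the second, $QW\subset(gH\cap\Omega')B_{C\rho}$ with $\Omega'$ compact. A maximal $\frac14$-separated subset shows that $gH\cap\Omega'$ is covered by boundedly many left translates of $H\cap B_{1/4}$. Also $B_{C\rho}$ is covered by boundedly many right translates of $B_\rho$. Now use that $G$ is unimodular.

**Lemma 2.2.** *Assume (NC). There is $\kappa>0$ such that*
$$\mu^m(\Omega\cap gHB_\rho)\le C_\Omega\,\rho^\kappa\sigma^m$$
*for all proper closed connected $H$, all $g\in G$, all $0<\rho\le1$ and all $m\ge\log(1/\rho)$.*

*Proof.* We have $\|T^j1_W\|_2^2\le\mu^{2j}(WW^{-1})|W|$. So for $0\le j\le m$, (2.1) gives
$$\sigma^{-m}\mu^m(Q)\le C_\Omega\big(\sigma^{-2j}\mu^{2j}(WW^{-1})\big)^{1/2}.$$
For $\rho$ bounded below, take $j=0$. For small $\rho$ we have $WW^{-1}\subset B_1\cap HB_{C\rho}$. We may assume $C_*\ge1$, and we apply (NC) with $j=\lfloor C_*^{-1}\log(1/(C\rho))\rfloor$. ∎

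The last estimate is a mixing inequality of the kind used in [BISG]. Non-compactness allows a short proof through the $ax+b$ group.

**Lemma 2.3.** *If $f\in L^2(G)$ is supported in a compact set $\Omega$, $\delta$ is small and $g\in B_\delta$, then*
$$\|\lambda(f)(1-\lambda(g))\|\le C_\Omega\,\delta^{1/2}\|f\|_2.$$

*Proof.* There are $X\ne0$ and $Y$ in $\mathfrak g$ with $[Y,X]=X$. The conjugates of $X$ span $\mathfrak g$, so we can choose a basis $X_1,\dots,X_d$ among them. Write $g=g_1\cdots g_d$, with $g_i=\exp(s_iX_i)$ and $s_i=O(\delta)$. Since
$$1-\lambda(g)=\sum_i(1-\lambda(g_i))\lambda(g_{i+1}\cdots g_d),$$
it suffices to treat $g=\exp(sX)$.

The group $\exp(\mathbb RX)$ has no non-zero invariant vector in $L^2(G)$. By the Stone–von Neumann theorem, we may realise $L^2(G)$ as a space of Hilbert-valued $L^2$ functions on $(\mathbb R^*,d\xi/|\xi|)$. In this model $\exp(xX)$ multiplies by $e^{ix\xi}$, and $\exp(tY)$ dilates $\xi$.

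Let $v,w$ be unit vectors and $v'=(1-\lambda(g))v$. Plancherel's formula in $x$, followed by integration in $t$, gives
$$\iint|\langle\lambda(e^{tY}e^{xX})v',w\rangle|^2dx\,dt\le2\pi\int\frac{|1-e^{is\xi}|^2}{|\xi|}\|v(\xi)\|^2\frac{d\xi}{|\xi|}\le4\pi|s|.$$
By right invariance of Haar measure, for some compact $\Omega'$,
$$\int_\Omega|\langle\lambda(h)v',w\rangle|^2dh\le\int_{\Omega'}\int_0^1\!\!\int_0^1|\langle\lambda(he^{tY}e^{xX})v',w\rangle|^2dx\,dt\,dh\le C_\Omega|s|.$$
Cauchy–Schwarz finishes the proof. ∎

## 3. The spectral gap criterion

### (NC) implies (SG)

Let $\delta$ be small, $n=\lceil2\log(1/\delta)\rceil$, and $\Delta_\delta=\lambda(\chi_\delta-\chi_{\delta/2})$.

**Claim.** *There is $c_1>0$ such that every positive measure $\beta\le\sigma^{-n}\mu^n$ carried by a ball $gB_{1/2}$ satisfies $\|\lambda(\beta)\Delta_\delta\|\le\delta^{c_1}$.*

Take $\gamma$ from the flattening lemma, with $\alpha=1/8$ and $\kappa$ from Lemma 2.2. Put $J=\lceil d/\gamma\rceil$ and $\gamma'=2^{-J-1}\gamma$.

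Let $\check\beta$ be the image of $\beta$ under inversion, and put $\eta=\check\beta*\beta$. This measure is symmetric, is carried by $B_1$, and is at most $\sigma^{-2n}\mu^{2n}$. Its mass $M$ is bounded by Lemma 2.2. If $M\le\delta^{\gamma'}$, then $\|\lambda(\beta)\Delta_\delta\|\le2\delta^{\gamma'/2}$ and we are done.

Otherwise put $\eta_j=(\eta/M)^{2^j}$ for $0\le j\le J$. These probability measures live in a fixed compact set, and
$$\eta_j^2\le\delta^{-\gamma}\sigma^{-m}\mu^m,\qquad m=2^{j+2}n.$$
By Lemma 2.2 they satisfy the non-concentration hypothesis of the flattening lemma at scale $\delta^2$. The norms $\|\eta_j*\chi_{\delta^2}\|_2$ are non-increasing in $j$ and start at $O(\delta^{-d})$. They are multiplied by at most $\delta^{2\gamma}$ at each step until they reach $\delta^{-1/4}$. Therefore $\|\eta_J*\chi_{\delta^2}\|_2\le\delta^{-1/4}$.

For $r\in\{\delta,\delta/2\}$ we have $\|\chi_{\delta^2}*\chi_r-\chi_r\|_1\le C\delta$. Lemma 2.3 now gives
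$$\|\lambda(\eta_J)\Delta_\delta\|\le\|\lambda(\eta_J*\chi_{\delta^2})\Delta_\delta\|+C\delta\le C\delta^{1/4}.$$
The operator $\lambda(\eta)=\lambda(\beta)^*\lambda(\beta)$ is positive. Jensen's inequality for its spectral measures gives
$$\|\lambda(\beta)\Delta_\delta\|^2\le4M\,\|\lambda(\eta_J)\Delta_\delta\|^{2^{-J}}.$$
This proves the claim.

The set $\{\|\mathrm{Ad}\,g\|\le e^{\varepsilon n}\}$ is covered by $Ce^{C\varepsilon n}$ balls $gB_{1/2}$. Split $\mu^n-\mu^n_{\rm far}$ accordingly. The claim and Lemma 2.1 give
$$\sigma^{-n}\|T^n\Delta_\delta\|\le Ce^{C\varepsilon n}\delta^{c_1}+2e^{-c(\varepsilon)n}.$$
Since $c_1$ does not depend on $\varepsilon$, a small fixed $\varepsilon$ makes the right side at most $\delta^{c_2}$, with $c_2>0$.

Put $\sigma_1=\sigma e^{-c_2/8}$ and $E=1_{[\sigma_1,\sigma]}(|T|)$. Then
$$\|E\Delta_\delta\|\le\sigma_1^{-n}\|T^n\Delta_\delta\|\le C\delta^{c_2/2}.$$
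Summing over the scales $\delta,\delta/2,\delta/4,\dots$ gives $\|E(1-\lambda(\chi_\delta))\|\le C\delta^{c_2/2}$. Since $0\le1-\lambda(\chi_\delta)^2\le1$, it follows that
$$\|T-\lambda(\mu*\chi_\delta*\chi_\delta)\|\le\sigma_1+C\delta^{c_2/2}.$$
For small $\delta$ this is (SG).

### (SG) implies (NC) and (ES)

Let $\sigma_0=\|T-\lambda(b)\|<\sigma$. Expanding the power gives
$$T^m=(T-\lambda(b))^m+\lambda(b_m),\qquad b_m\in C_c(G),\quad\|b_m\|_\infty\le C^m.\tag{3.1}$$
Inserting this in (2.1), we obtain, for every closed subgroup $H$,
$$\mu^m(B_1\cap HB_\rho)\le C\sigma_0^m+C^m|W|.\tag{3.2}$$
A proper closed subgroup is Haar-null, so letting $\rho\to0$ gives (ES).

For (NC), it suffices to show that $|W|\le C\rho$ uniformly over proper closed connected $H$, and then to take $C_*$ large in (3.2). This is clear for $H=\{e\}$. Otherwise $\mathfrak h=\mathrm{Lie}(H)$ is a non-zero proper subspace, and no such subspace is an ideal. By compactness of Grassmannians, there are a uniform $c>0$ and a unit vector $X$ with
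$$\operatorname{dist}(\mathrm{Ad}(e^{sX})\mathfrak h,\mathfrak h)\ge c|s|\qquad(|s|\le c).$$
Elements of $WW^{-1}$ move $\mathfrak h$ by $O(\rho)$. So a fixed compact set contains at least $c/\rho$ disjoint translates $e^{sX}W$, and the bound follows.

### (ES) implies (NC) for algebraic measures

Let $H$ be proper, closed and connected. Put $\rho=e^{-C_*n}$ and
$$F=\operatorname{supp}\mu^{2n}\cap B_1\cap HB_\rho.$$
We show that $F$ lies in a proper algebraic subgroup when $C_*$ and $n$ are large, uniformly in $H$.

There are unit vectors $v,w\in\mathfrak g$ with $\langle\mathrm{Ad}(h)v,w\rangle=0$ for all $h\in H$. Every product $g$ of at most $d^2$ elements of $F$ then satisfies $|\langle\mathrm{Ad}(g)v,w\rangle|\le C\rho$. The matrices of these products span the unital algebra $\mathcal B$ generated by $\mathrm{Ad}(F)$.

Suppose $\mathcal B$ equals $\mathcal A=\operatorname{span}\mathrm{Ad}(G)$, and choose a basis of $\mathcal A$ among these matrices. A non-zero maximal minor of that basis lies in a fixed number field. Its denominator and conjugates have size $e^{O(n)}$, so its modulus is at least $e^{-O(n)}$. Cramer's rule gives
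$$|\langle Xv,w\rangle|\le e^{O(n)}\rho\qquad(X\in\mathcal A,\ \|X\|=1).$$
But $\mathcal A$ acts irreducibly, so the maximum of the left side is bounded below uniformly in $v,w$. This is a contradiction for large $C_*$.

Hence $F$ lies in the proper algebraic subgroup $\mathrm{Ad}^{-1}(\mathcal B)$, and (ES) gives (NC).

## 4. The limit theorems

Assume (SG). Fix $\sigma_1\in(\sigma_0,\sigma)$ and let $E=1_{[\sigma_1,\sigma]}(|T|)$. By (3.1),
$$\|(1-\lambda(g))E\|\le\sigma_1^{-m}\big(2\sigma_0^m+\|b_m-\delta_g*b_m\|_1\big).$$
Letting $g\to e$ and then $m\to\infty$ shows that
$$\lim_{g\to e}\|(1-\lambda(g))E\|=0.\tag{4.1}$$
The group $\Gamma_2=\bigcup_n\operatorname{supp}\mu^{2n}$ has index at most two in $\Gamma$. It is dense because $G$ is connected.

### The top eigenfunction

For $F\in L^2(G)$, let $F^\sharp\in L^2(G/P)$ be the square root of the density of the image of $|F|^2dg$. Cauchy–Schwarz on the fibres gives Herz's inequality
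$$|\langle\lambda(g)F,F\rangle|\le\langle\pi(g)F^\sharp,F^\sharp\rangle.\tag{4.2}$$
Since $P$ is amenable, $\pi$ is weakly contained in $\lambda$. Consequently $\|\pi(\mu)\|=\sigma$ and $\|\pi(\mu)-\pi(b)\|\le\sigma_0$. The operator $\pi(b)$ has a continuous kernel on a compact space, so it is compact. Thus $\pi(\mu)$ has essential spectral radius at most $\sigma_0$, and $\sigma^2$ is an isolated eigenvalue of $\pi(\mu)^2$.

If $f$ is a real eigenfunction for this eigenvalue, then $|f|$ also maximises the Rayleigh quotient. Hence $f^+$ and $f^-$ belong to the eigenspace. The set where a non-negative eigenfunction is positive is invariant, modulo null sets, under $\Gamma_2$ and therefore under $G$. So $f$ has constant sign.

It follows that the eigenspace is spanned by a positive unit vector $\varphi$, and $\pi(\mu)\varphi=\sigma\varphi$. Set $\psi(g)=\langle\pi(g)\varphi,\varphi\rangle$.

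**Lemma 4.1.** *If $F_j$ are unit vectors in the range of $E$ and $\|TF_j\|\to\sigma$, then $\langle\lambda(g)F_j,F_j\rangle\to\psi(g)$ locally uniformly.*

*Proof.* By (4.2), $\langle\pi(\mu)^2F_j^\sharp,F_j^\sharp\rangle\to\sigma^2$, so $F_j^\sharp\to\varphi$. By (4.1) the coefficients $\langle\lambda(g)F_j,F_j\rangle$ are equicontinuous. Any limit point $\psi'$ satisfies $|\psi'|\le\psi$, and
$$\int\psi'\,d\mu^{2n}=\sigma^{2n}=\int\psi\,d\mu^{2n}\qquad\text{for all }n.$$
So $\psi'=\psi$ on $\Gamma_2$, and hence everywhere. ∎

In particular $\langle TF_j,F_j\rangle\to\sigma$ for every such sequence, so $-\sigma$ is not in the spectrum of $T$. Increasing $\sigma_1$, we may assume that the spectrum lies in $(-\sigma_1,\sigma]$.

### Polynomials in $\mu$

Let $\tau$ be the Plancherel trace on the von Neumann algebra of the unimodular group $G$ [D, §13.10]. It is faithful and normal. An operator $X$ in this algebra has $\tau(X^*X)<\infty$ exactly when it is convolution by some $F\in L^2(G)$, and then $\tau(X^*X)=\|F\|_2^2$.

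By (4.1), $E\le4E\lambda(\chi_\delta)^2E$ for small $\delta$. Hence $\tau(E)\le4\|\chi_\delta\|_2^2<\infty$. So $\vartheta(I)=\tau(1_I(T))$ is a finite measure on $[\sigma_1,\sigma]$ whose support contains $\sigma$.

Let $p_n$ be real polynomials such that each $p_n(\mu)$ is a positive measure. Suppose that
$$p_n(x)\sim h(x)z(x)^n\ \text{ uniformly on }[\sigma_1,\sigma],\qquad\sup_{|x|\le\sigma_1}|p_n(x)|\le Cn\,z(\sigma_1)^n,\tag{4.3}$$
where $h,z$ are smooth and positive and $z'>0$. Put $Z_n=\int p_n\,d\vartheta$. Then $Z_n=z(\sigma)^ne^{o(n)}$.

For large $n$, the operator $Z_n^{-1/2}(p_n(T)E)^{1/2}$ is convolution by a unit vector $F_n$ in the range of $E$. The spectral measure of $F_n$ for $T$ is $p_n\vartheta/Z_n$, which concentrates at $\sigma$. So Lemma 4.1 applies to $F_n$.

Take $f(g)=\langle\lambda(g)f_1,f_2\rangle$ with $f_1,f_2\in C_c(G)$. Splitting $p_n(T)$ along $E$ and $1-E$ gives
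$$\frac{p_n(\mu)(f)}{Z_n}=\frac{\langle p_n(T)f_1,f_2\rangle}{Z_n}=\int f(g)\langle F_n,\lambda(g)F_n\rangle\,dg+o(1)\longrightarrow\int f\psi\,dg.$$
Such functions $f$ approximate any element of $C_c(G)$ uniformly, with supports in a fixed compact set. By positivity,
$$p_n(\mu)/Z_n\longrightarrow\psi\,dg\quad\text{vaguely}.\tag{4.4}$$

**Random walks.** Take $p_n(x)=x^n$. Comparing (4.4) with Kogler's theorem gives
$$\int x^n\,d\vartheta\sim c\,\sigma^nn^{-\ell/2}.$$
This proves (LLT).

Karamata's Tauberian theorem now gives $\vartheta([\sigma-t,\sigma])\sim c\,t^{\ell/2}$ as $t\to0$. Since $z'(\sigma)>0$, its Abelian counterpart gives $Z_n\sim c'z(\sigma)^nn^{-\ell/2}$ for every sequence satisfying (4.3).

**Word balls.** Let $\Gamma$ be free as in Theorem A, and put $q=2k-1$. The usual recursion for spheres shows that $1_{S^n}=p_n(\mu)$, where
$$\sum_np_n(x)y^n=\frac{1+y}{1-2kxy+qy^2}.$$
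If $z,\tilde z$ are the roots of $z^2-2kxz+q$, with $|z|\ge|\tilde z|$, then
$$p_n(x)=\sum_{i+j\in\{n-1,n\}}z^i\tilde z^j.$$
Thus $|p_n(x)|\le(2n+1)|z|^n$, and $|z|=\sqrt q$ when $|x|\le\sqrt q/k$. For $x>\sqrt q/k$ we have $p_n(x)\sim z^n(z+1)/(z-\tilde z)$.

Condition (NC) with $H=\{e\}$ gives $\sigma>\sigma_\Gamma$, and $\sigma_\Gamma=\sqrt q/k$ by Kesten's formula. Choose $\sigma_1>\sqrt q/k$. Then (4.3) holds with $z(\sigma)=\omega$, and (1.1) follows. Theorem A is proved. ∎

### Proof of Corollary B

1. Proper algebraic subgroups $H$ of $\mathrm{SL}_2(\mathbb R)$ are virtually solvable. So $\ell^2(\Gamma/(\Gamma\cap H))$ is weakly contained in $\ell^2(\Gamma)$, and $\mu^{2n}(H)\le\sigma_\Gamma^{2n}$. Since $\mu^{2n}(e)^{1/2n}\to\sigma_\Gamma$, condition (ES) is equivalent to $\sigma>\sigma_\Gamma$.

   In the free case, if $\sigma=\sqrt q/k$ then $|S^n\cap U|\le C_U\|p_n(T)\|\le C_U\,nq^{n/2}$. If $\sigma>\sqrt q/k$, then (1.1) holds with $\omega>\sqrt q$.

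2. By Jensen's inequality on the unit circle,
$$\langle\pi(g)1,1\rangle=\int\|gv\|^{-1}dv\ge\exp\Big(-\int\log\|gv\|\,dv\Big)=\frac2{\|g\|+\|g\|^{-1}}.$$
   For $\|g\|<\sqrt q$ this exceeds $\sqrt q/k$. Hence $\sigma>\sigma_\Gamma$. A discrete group has $\sigma=\sigma_\Gamma$, and a subgroup that is neither discrete nor dense is virtually solvable. So $\Gamma$ is dense and part 1 applies.

3. Since $\Gamma_2$ is dense, $\operatorname{supp}\mu$ lies in no coset of a proper algebraic subgroup. Uniform escape, applied to $\mathrm{Ad}(\Gamma)$, gives $\mu^{2n}(H)\le(1-p\epsilon_d)^{2n}$ for all proper algebraic $H$. Take
$$V=\{g:\langle\pi(g)1,1\rangle>1-p\epsilon_d\}.$$
   Then $\sigma>1-p\epsilon_d$, and (ES) holds. ∎

## 5. The counterexample

We use the notation of Theorem C, and reuse other letters freely. Write $p(n)=(1+n)^{-3/2}$.

The support of $\nu$ generates
$$\Lambda=\{u(Y)D^S:\ Y\in\mathbb Z[1/2],\ S\in\mathbb Z\}.$$
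The closure of $\Gamma=\langle\Lambda,a\rangle$ contains the two distinct unipotent subgroups $N$ and $aNa$. So $\Gamma$ is dense.

### 5.1 The affine walk

An element with law $\nu^n$ has the form
$$x=u(Y)D^{S_n},\qquad Y=\sum_{i=1}^n\big(\xi_i4^{S_{i-1}}+\xi_i'4^{S_i}\big).$$
Here $(S_i)$ is a lazy simple random walk started at $0$, which we call the *path* of $x$. The signs are independent of the path. Put
$$M=\max_iS_i,\qquad M'=M-S_n,\qquad L=\max(M,M').$$
The reflection principle and the formula $\mathbb P(S_n=j)=4^{-n}\binom{2n}{n+j}$ give
$$\mathbb P(M=j,M'=j')=\mathbb P(S_n=j+j')-\mathbb P(S_n=j+j'+2)\le C(1+j+j')p(n).\tag{5.1}$$
For $j=j'=0$, this probability is also at least $c\,p(n)$.

For an integer $r\ge1$, call the path *$r$-rich* if $\max S_i-\min S_i\ge r$ or $n\ge16^r$. This holds in particular when $L\ge r$.

**Lemma 5.1.**

(a) *Conditionally on an $r$-rich path, $\sup_y\mathbb P(|Y-y|\le4^{M-r})\le2^{-r}$.*

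(b) $\nu^n(e)\le C\exp(-cn^{1/3})$.

(c) *There is a compact set $\Omega_0$ with $\nu^n(\Omega_0)\ge c\,p(n)$ for all $n$.*

*Proof.* (a) If the range is at least $r$, choose one sign at each of the top $r$ levels and fix all other signs. The $2^r$ resulting values of $Y$ are more than $2\cdot4^{M-r}$ apart.

Otherwise $n\ge16^r$, and one of the top $r$ levels carries at least $4^r$ signs. Their sum takes each value with probability at most $2^{-r}$. The resulting values of $Y$ have the same separation.

(b) The range is less than $r$ with probability at most $Ce^{-cn/r^2}$. Apply (a) with $r=\lceil n^{1/3}\rceil$.

(c) We have $|Y|\le2\sum_i4^{S_i}$. The Markov property, time reversal and (5.1) give
$$\mathbb P(M=M'=0,\ S_i=-j)\le C(1+j)^2p(i)p(n-i).$$
Summing shows that $\mathbb E[\,|Y|\mid M=M'=0\,]$ is bounded. Apply Markov's inequality. ∎

### 5.2 Words in the half-turn

Let $a$ be the half-turn about $s+i/t$, with $t>0$:
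$$a=u(s)\begin{pmatrix}0&-1/t\\t&0\end{pmatrix}u(-s).$$
For almost every $(s,t)$ there is $C$ such that
$$|R(s,t)|\ge\exp(-Cm^3h)\tag{5.2}$$
for all integers $m,h\ge1$ and all non-zero integer polynomials $R$ with degree at most $m$ in each variable and coefficients bounded by $e^h$.

Indeed, there are at most $e^{9m^2h}$ such polynomials. In a fixed box, the set $\{|R|<\eta^2\}$ has area at most $Cm\eta^{1/m}$. To see this, first discard those $s$ for which the leading coefficient in $t$ has modulus less than $\eta$, and then factor in $t$. Now take $\eta=e^{-10m^3h}$ and apply Borel–Cantelli.

Fix $(s,t)$ satisfying (5.2). Write $\mathsf c(g)$ for the lower left entry of a matrix $g$, and consider words
$$w=a\,x_1\,a\cdots x_{m-1}\,a,\qquad x_i=u(Y_i)D^{e_i}\in\Lambda\setminus\{e\}.\tag{5.3}$$
Put $J=\begin{pmatrix}0&-1\\1&0\end{pmatrix}$ and $\beta_i=Y_i+(4^{e_i}-1)s$. Conjugating by $u(s)$ and by $\operatorname{diag}(t^{1/2},t^{-1/2})$ gives
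$$\mathsf c(w)=t\,\mathsf c\big(J\,u(t\beta_1)D^{e_1}J\cdots u(t\beta_{m-1})D^{e_{m-1}}J\big).\tag{5.4}$$
This is a rational polynomial in $s,t$, of degree at most $m$ in each. Its coefficient of $t^m$ is $\prod_i2^{-e_i}\beta_i$, a non-zero polynomial in $s$. By (5.2), $\mathsf c(w)\ne0$. Consequently $\Gamma$ is the free product $\Lambda*\langle a\rangle$.

Now let the $x_i$ in $w$ be independent, with laws $\nu^{n_i}$. Let $\mathcal R$ be the event that none of them equals $e$.

**Lemma 5.2.** *There is $C_1$ such that, for every $r\geq1$ and conditionally on any choice of paths,*
$$\mathbb P\big(\mathcal R,\ |\mathsf c(w)|<e^{-C_1m^4r}\big)\le(m-1)2^{-r}.$$

*Proof.* Suppose first that no path is $r$-rich. Then $|e_i|<r$, $Y_i\in4^{-r}\mathbb Z$ and $|Y_i|\le2\cdot64^r$. By (5.4), $8^{rm}\mathsf c(w)$ is an integer polynomial with coefficients at most $e^{Cmr}$, and it is non-zero on $\mathcal R$. By (5.2) the probability is zero for a suitable $C_1\ge1$.

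We now use induction on $m$. Suppose $x_i$ has an $r$-rich path, and write $w=w_1x_iw_2$. The words $w_1,w_2$ have the form (5.3), with $m_1+m_2=m$. Direct multiplication gives
$$\mathsf c(w)=\mathsf c(w_1D^{e_i}w_2)+2^{-e_i}Y_i\,\mathsf c(w_1)\mathsf c(w_2).$$
Note that $2^{-e_i}4^{M_i}\ge1$. Conditionally on $w_1,w_2$, Lemma 5.1(a) therefore shows that
$$|\mathsf c(w)|\ge4^{-r}|\mathsf c(w_1)\mathsf c(w_2)|$$
outside an event of probability at most $2^{-r}$. Since $m^4\ge m_1^4+m_2^4+2$, the induction closes. ∎

### 5.3 Approximate returns

**Proposition 5.3.** *There is $C$ such that, for every compact $\Omega$,*
$$\mathbb P(\mathcal R,\ w\in\Omega)\le C_\Omega\,C^m\prod_{i=1}^{m-1}p(n_i).$$

*Proof.* Condition on all paths, and realise $\pi$ on $L^2(\mathbb R)$. For $0<i<m$, put
$$X_i=\mathbb E\big[1_{x_i\ne e}\,\pi(x_i)\big].$$
Let $X_0=X_m=\mathbb E\,\pi(u(y))$, with $y$ uniform on $[-1,1]$, and set $M_i=M_i'=0$ for $i=0,m$. All the $X_i$ are contractions preserving non-negative functions. Put
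$$\mathcal X=X_0\pi(a)X_1\pi(a)\cdots\pi(a)X_m.$$
The matrix coefficient of a strictly positive vector is bounded below on compact sets. Hence
$$\mathbb P(\mathcal R,\ w\in\Omega\mid\text{paths})\le C_\Omega\|\mathcal X\|.\tag{5.5}$$

Fix an integer $r$. *Mark* the indices $0$ and $m$, and every index $i$ with $L_i\ge r^6$. Let $\mathcal N_r$ count the indices of the latter kind. Call two consecutive marked indices $i<j$ a *good pair* if
$$j-i\le r\qquad\text{and}\qquad M_i'+M_j\ge r^6.$$
We claim that, for $r\ge r_0$, every good pair satisfies
$$\|X_i\pi(a)\cdots\pi(a)X_j\|\le e^{-r/4}.\tag{5.6}$$

By positivity we may drop the indicators in $X_i$ and $X_j$. Write $x_i=D^{M_i}u(y_i)D^{-M_i'}$, and likewise for $j$. Let $I$ be any closed interval of length $2\cdot4^{-r}$. Then $\mathbb P(y_i\in I)\le2^{-r}$, by Lemma 5.1(a) or, at an endpoint, by the definition. For $V_i=\mathbb E\,\pi(u(y_i))$, Cauchy–Schwarz gives
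$$\|1_IV_if\|_2^2\le\int|f(z)|^2\,\mathbb P(z+y_i\in I)\,dz\le2^{-r}\|f\|_2^2.$$
Applying this also to $-y_i$ shows that $\|1_IV_i\|$ and $\|V_i1_I\|$ are at most $2^{-r/2}$. The same holds for $V_j$.

Let $w'=ax_{i+1}\cdots x_{j-1}a$ and $g=D^{-M_i'}w'D^{M_j}$. Apply Lemma 5.2 to $w'$. After discarding an event of probability at most $r2^{-r}$, whenever the inner letters are non-trivial we have
$$|\mathsf c(g)|=2^{M_i'+M_j}|\mathsf c(w')|\ge2^{r^6}e^{-C_1r^5}\ge4^r.$$
As a Möbius map,
$$g(z)=g(\infty)-\frac1{\mathsf c(g)^2\,(z-g^{-1}(\infty))}.$$
Let $I^\pm$ be the intervals of radius $4^{-r}$ about $g^{\pm1}(\infty)$. Then $g$ maps the complement of $I^-$ into $I^+$, so
$$\|V_i\pi(g)V_j\|\le\|1_{I^-}V_j\|+\|V_i1_{I^+}\|\le2\cdot2^{-r/2}.$$
Averaging over $w'$ bounds the left side of (5.6) by $2\cdot2^{-r/2}+r2^{-r}$. This proves (5.6).

Each index with $L_i\ge r^6$ belongs to a consecutive marked pair satisfying the second condition of goodness. So there are at least $\mathcal N_r/2$ such pairs. At most $m/r$ of them violate the first condition. At least half of the remaining pairs can be chosen with no index in common. Therefore
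$$\|\mathcal X\|\le\exp\big(m/8-r\mathcal N_r/16\big)\qquad\text{for every }r\ge r_0.$$
Take the geometric mean of these bounds, with weights proportional to $r^{-3/2}$. This yields
$$\|\mathcal X\|\le C^m\prod_i\exp\big(-cL_i^{1/12}\big).$$
By (5.1), $\mathbb E\exp(-cL_i^{1/12})\le Cp(n_i)$. Averaging (5.5) over the independent paths finishes the proof. ∎

### 5.4 The walk on the free product

Put $\theta=\nu+\varepsilon\delta_a$. In the Cayley graph of $\Lambda*\langle a\rangle$, every $a$-edge is a bridge. We use the standard excursion decomposition for free products [W, §9].

Give a $\nu$-step $x$ the weight $z\nu(x)$, and an $a$-step the weight $z\varepsilon$. Let $\mathcal E(z)$ be the total weight of first-return loops at $e$ that begin with $a$, and put
$$\zeta(z)=\frac z{1-\mathcal E(z)}.$$
A path from $e$ to a point of $\Lambda$ is a $\nu$-path with a sequence of such loops inserted at each vertex. Thus
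$$\sum_nz^n\,\theta^n|_\Lambda=z^{-1}\sum_{k\ge0}\zeta(z)^{k+1}\nu^k.\tag{5.7}$$

Let $\Phi$ be the first-return generating function of $\nu$ on $\Lambda$. First-return loops beginning with a $\nu$-step have total weight $(1-\mathcal E)\Phi(\zeta)$. A loop counted by $\mathcal E$ consists of two $a$-steps with a sequence of these loops between them. Hence
$$\mathcal E=\frac{\varepsilon^2\zeta^2(1-\mathcal E)^2}{1-(1-\mathcal E)\Phi(\zeta)}.\tag{5.8}$$

By Lemma 5.1(b), $\Phi(1)<1$ and $\Phi\in C^2[0,1]$. For small $\varepsilon$, the implicit function theorem solves (5.8) for $\mathcal E$ as a function of $\zeta\in[0,1]$. The unique small solution is non-negative, is analytic on $[0,1)$, and has $C^2$ norm $O(\varepsilon^2)$.

So $\zeta\mapsto z=\zeta(1-\mathcal E)$ is a $C^2$ diffeomorphism of $[0,1]$ onto an interval $[0,z_0]$, with $\frac12\le z_0\le1$. Its inverse agrees near zero with the power series $\zeta(z)$, which has non-negative coefficients. By Pringsheim's theorem and monotone convergence, they agree on all of $[0,z_0]$.

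Thus $y\mapsto\zeta(z_0y)$ is the generating function of a positive integer random variable. It equals $1$ with positive probability. Its mean is at most $2$ and its variance is bounded, uniformly for small $\varepsilon$. Let $\Sigma_k$ be a sum of $k$ independent copies. Then (5.7) becomes
$$\omega_n:=z_0^n\,\theta^n|_\Lambda=z_0^{-1}\sum_{k\ge0}\mathbb P(\Sigma_{k+1}=n+1)\,\nu^k.\tag{5.9}$$
We claim that
$$c\,n^{-3/2}\le\sum_{k\ge1}\mathbb P(\Sigma_k=n)\,k^{-3/2}\le Cn^{-3/2},\tag{5.10}$$
with $C$ independent of small $\varepsilon$.

The sum $\sum_k\mathbb P(\Sigma_k=n)$ is at most $1$, and it is bounded below by the renewal theorem. Only $k\le n$ contributes. This gives the lower bound, and the upper bound for the terms with $k\ge n/4$. For $k<n/4$, Chebyshev's inequality gives $\mathbb P(\Sigma_k=n)\le Ck/n^2$, so these terms contribute $O(n^{-3/2})$.

### 5.5 Proof of Theorem C

**Lower bound.** Lemma 5.1(c), (5.9) and (5.10) give $z_0^n\theta^n(\Omega_0)\ge c\,p(n)$. Finitely many $\Gamma$-translates of any non-empty open set $U$ cover $\Omega_0$, and $\theta(e)>0$. So $z_0^n\theta^n(U)\ge c_U\,p(n)$ for large $n$.

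**Upper bound.** A path to a reduced word $x_0ax_1\cdots ax_m$ must cross its $m$ bridges in order. Cut the path at the first crossing of each bridge. Writing $\omega_n^\circ$ for $\omega_n$ with its atom at $e$ removed, we obtain
$$z_0^n\theta^n\le\sum_{m\ge0}\varepsilon^m\sum_{n_0+\dots+n_m=n-m}\omega_{n_0}*\delta_a*\omega_{n_1}^\circ*\cdots*\omega_{n_{m-1}}^\circ*\delta_a*\omega_{n_m}.\tag{5.11}$$
The term with $m=0$ is $\omega_n$.

Each term of (5.11), including its factor $\varepsilon^m$, gives a compact set $\Omega$ mass at most
$$C_\Omega\,(C\varepsilon)^m\prod_{i=0}^mp(n_i),\tag{5.12}$$
with $C$ independent of $\varepsilon$ and $\Omega$. To see this, expand every factor by (5.9). If an end letter is non-trivial, multiply by $a$ on that side, enlarging $\Omega$. If it is trivial, use $\nu^k(e)\le Cp(k)$. The remaining word has the form (5.3), so Proposition 5.3 and (5.10) give (5.12).

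Since $\sum_i(1+n_i)=n+1$, the largest $n_i$ satisfies $p(n_i)\le(m+1)^{3/2}p(n)$. Summing over the other indices, the terms with a given $m$ contribute at most
$$C_\Omega\,(C'\varepsilon)^mp(n).$$
Those whose second largest $n_i$ exceeds $R$ contribute at most
$$C_\Omega\,(C'\varepsilon)^mR^{-1/2}p(n).$$

Take $\varepsilon<1/(2C')$. Then $z_0^n\theta^n(\Omega)\le C_\Omega\,p(n)$. The two bounds determine the exponential rate of $\langle T^{2n}f,f\rangle$ for every non-zero, non-negative $f\in C_c(G)$. The spectral theorem therefore gives $\sigma=1/(z_0(1+\varepsilon))$. So $z_0^n\theta^n=\sigma^{-n}\mu^n$, and $\mu^n(U)\asymp\sigma^nn^{-3/2}$.

**Singularity.** Consider the terms of (5.11) with $m\le R$ and with at most one $n_i$ greater than $R$. They are supported in a closed set $F_R$, independent of $n$, which is a finite union of sets $\gamma\overline\Lambda\gamma'$ with $\gamma,\gamma'\in\Gamma$. The remaining terms give
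$$n^{3/2}\sigma^{-n}\mu^n(\Omega\setminus F_R)\le C_\Omega\big(2^{-R}+R^{-1/2}\big).$$
Hence every vague limit point is carried by $\bigcup_RF_R$. Since $\overline\Lambda=ND^{\mathbb Z}$, this union lies in $\Gamma N\Gamma$. ∎
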